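\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\id{\mathrm{id}}
\newcommand\osc{\operatorname{osc}}
\newcommand\pw{\mathrm{pw}}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}

\title{Global conjugacy classes of interval exchange maps:
proper embedding and the sharp loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
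\maketitle

\begin{abstract}
For almost every interval exchange map $T_0$ of genus $g\ge2$ and every
integer $r\ge2$, we show that a $C^r$ conjugacy between $T_0$ and a
generalized interval exchange map $T$ is bounded in terms of the $C^k$ size
of $T$, for any $k>r+1$ and with no smallness assumption.
The full $C^r$ conjugacy class is a closed $C^1$ submanifold of the space of
$C^k$ maps if $k>r+2-\theta_*$, and is not a $C^1$ submanifold if
$r+1<k<r+2-\theta_*$. Here $\theta_*=\min(\theta_g,1-\theta_2)$, where the
$\theta_i$ are the Kontsevich--Zorich exponents.
This answers two questions of Marmi, Moussa and Yoccoz.
The main difficulty is a loss of derivatives in the fixed-point map, which we
handle by adapting a construction of invariant manifolds for viscous shock
waves.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study the smooth conjugacy class of a typical interval
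exchange map as a subset of the space of all nonlinear interval exchanges.
Marmi, Moussa and Yoccoz \cite{MMY2} described the part of this class
obtained from conjugacies near the identity, and interpreted it as a local
stable manifold for renormalization. They asked whether the whole class is
properly embedded, and how many derivatives their theorem really requires.
In genus one both questions are settled by the theory of Herman and Yoccoz
\cite{H1,Y}. We answer them in every genus $g\ge2$.

Two obstacles have to be overcome. There is no Denjoy--Koksma inequality, so
that global bounds must come from another source. And the fixed-point map
that produces the conjugacy loses a derivative when one takes differences.
For both we follow the plan used by Zumbrun \cite{Z} to construct center
stable manifolds of viscous shocks without parabolic smoothing.
The infinite-dimensional part of the unknown is solved for implicitly in
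terms of a finite-dimensional part, high norms are slaved to low ones by a
nonlinear damping estimate, and two forms of the same equation are used
together, one for size and the other for regularity.

Consider a standard interval exchange map $T_0$ of $I=[0,1]$, with
irreducible combinatorics and $d$ intervals of continuity $I_\alpha$.
Its suspension has genus $g$ and $s$ marked points, with $d=2g+s-1$.
We assume throughout that $g\ge2$.
For real $k\ge 1$, let $\cX^k$ be the set of generalized interval exchange
maps of $I$ with the same combinatorics, whose branches extend to increasing
$C^k$ diffeomorphisms of closed intervals. For noninteger $k$, $C^k$ is the
H\"older class, with norm $\|\cdot\|_k$.
As coordinates of $T\in\cX^k$ we take the lengths $\lambda^t_\alpha$,
$\lambda^b_\alpha$ of the domains and images of the branches, and the
{\it profiles} $f_\alpha$, that is, the branches rescaled affinely to
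diffeomorphisms of $[0,1]$. Then $\cX^k$ is open in an affine Banach space.
A subset is {\it bounded} if the lengths are bounded below on it and
$\|\log Df_\alpha\|_{k-1}$ is bounded above.
The {\it simple deformations} of $T_0$ are the maps that have the same
singularities as $T_0$ and agree with it near the endpoints of each
$I_\alpha$. They form an open subset $\cX^k_{\rm s}$ of a normed affine
subspace.

For an integer $r\ge2$, set
$$
\cC^{k,r}:=\{T\in\cX^k:\ T=h\circ T_0\circ h^{-1}\text{ for some }
h\in \mathrm{Diff}_+^r(I)\}.
$$
If $T_0$ is minimal, the conjugacy $h=h_T$ is unique, because a
diffeomorphism commuting with $T_0$ has a continuous invariant derivative.

After $n$ elementary steps, Rauzy--Veech induction produces the first return
map $T_0^{(n)}$ to an interval $I^{(n)}=[0,\ell_n]$, with intervals of
continuity $I^{(n)}_\alpha$ and return times $q^{(n)}_\alpha$.
The intervals $T_0^jI^{(n)}_\alpha$, $0\le j<q^{(n)}_\alpha$, are the
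{\it floors of level $n$}. They partition $I$. Put
$$
\Sigma_n\varphi:=\sum_{0\le j<q^{(n)}_\alpha}\varphi\circ T_0^j
\quad\text{on }I^{(n)}_\alpha .
$$
On piecewise constant functions, identified with $\R^d$, $\Sigma_n$ acts by a
matrix $B_n\in SL(d,\mathbb Z)$. Let $H\subset\R^d$ be the $2g$-dimensional
kernel of the boundary operator, recalled in Section \ref{s:prelim}.
We make the following assumptions.
\medskip

(D1)\quad $T_0$ is uniquely ergodic. For each $\e>0$,
$\sum_n\ell_n^\e<\infty$ and there is $c>0$ with
$$
|I^{(n)}_\alpha|\ge c\ell_n^{1+\e},\qquad
q^{(n)}_\alpha\ge c\ell_n^{-1+\e},\qquad
|T_0^j(x)-y|\ge c(1+j)^{-1-\e},
$$
the last for all $j\ge0$ and all singularities $x$ of $T_0^{-1}$ and $y$ of
$T_0$.
\medskip

(D2)\quad There is a basis $e_1,\dots,e_d$ of $\R^d$ with
$|B_ne_i|=\ell_n^{-\vartheta_i+o(1)}$. The $\vartheta_i$, in decreasing
order, are numbers $1=\theta_1>\theta_2\ge\dots\ge\theta_g>0$, then $s-1$
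zeros, then $-\theta_g,\dots,-\theta_1$. The spans $E^u$ and $E^s$ of the
$e_i$ with $\vartheta_i>0$ and with $\vartheta_i<0$ satisfy
$E^u\oplus E^s=H$.
\medskip

Let $\pi_i$ be the coordinate projections of this basis, and put
$G_i(n,j):=B_n\pi_iB_j^{-1}$. Define the Green function $G(n,j)$ to be
$\sum_{\vartheta_i<0}G_i(n,j)$ for $j\le n$, and
$-\sum_{\vartheta_i>0}G_i(n,j)$ for $j>n$.
\medskip

(D3)\quad There are times $n_i<n_i'<n_i''\le n_{i+1}$, with $n_i''-n_i$
bounded and $\log(1/\ell_{n_i})=O(i)$, such that $B_{n_i'}B_{n_i}^{-1}$ and
$B_{n_i''}B_{n_i'}^{-1}$ have positive entries and
$\sup_i\sum_{j\ge0}\|G(n_i,j)\|<\infty$.
\medskip

These conditions hold for Lebesgue almost every $T_0$, with $\theta_i$ the
Kontsevich--Zorich exponents of its Rauzy class; see Appendix \ref{s:app}.
Set
$$
\theta_*:=\min(\theta_g,1-\theta_2)\in(0,\tfrac12],\qquad
d^*:=(g-1)(2r+1)+s .
$$
We first obtain a global a priori bound for the conjugacy.

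\begin{theorem}\label{t:bound}
Assume (D1)--(D3). Let $r\ge2$, $k>r+1$ and
$0<\kappa<\min(\theta_*,k-r-1)$. Then $\|\log Dh_T\|_{r-1+\kappa}$ is bounded
on every bounded subset of $\cC^{k,r}$. In particular, $\cC^{k,r}$ is closed
in $\cX^k$, and $T\mapsto h_T$ is continuous from $\cC^{k,r}$ to
$C^{r+\kappa}$.
\end{theorem}

The second result gives the global manifold structure. By a $C^1$
submanifold we mean a set that is locally the graph of a $C^1$ map, relative
to a topological direct sum decomposition.

\begin{theorem}\label{t:manifold}
Assume (D1)--(D3). Let $r\ge2$ and $k>r+2-\theta_*$. Then $\cC^{k,r}$ is a
closed $C^1$ submanifold of $\cX^k$ of codimension $d^*+rs$, and
$\cC^{k,r}\cap\cX^k_{\rm s}$ is a closed $C^1$ submanifold of $\cX^k_{\rm s}$
of codimension $d^*$.
\end{theorem}

The third shows that the restriction on $k$ is sharp.

\begin{theorem}\label{t:sharp}
Assume (D1)--(D3). Let $r\ge2$ and $r+1<k<r+2-\theta_*$. Then neither
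$\cC^{k,r}\subset\cX^k$ nor
$\cC^{k,r}\cap\cX^k_{\rm s}\subset\cX^k_{\rm s}$ is a $C^1$ submanifold, of
any codimension, in any neighborhood of $T_0$.
\end{theorem}

\begin{remark}
In genus two, $\theta_2=1/3$ for surfaces with one double zero and
$\theta_2=1/2$ for surfaces with two simple zeros \cite{Ba}. The critical
regularity is therefore $r+5/3$ and $r+3/2$, respectively.
\end{remark}

\subsection{Discussion and open problems}

The theorem of \cite{MMY2} states that the $C^{r+3}$ simple deformations
conjugate to $T_0$ by a diffeomorphism $C^r$-close to the identity form a
$C^1$ submanifold of codimension $d^*$. Problem 3 of \cite[\S1.2]{MMY2} asks
whether the full class is properly embedded: if $h_n\to\infty$ in
$\mathrm{Diff}^r$, can $h_nT_0h_n^{-1}$ converge to $T_0$, or remain bounded,
in $C^{r+3}$? By Theorem \ref{t:bound}, for almost every $T_0$ neither can
happen, even in $C^{r+1+\tau}$ with $\tau>0$.
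Problem 6 ends with the question of the optimal loss of differentiability.
The authors note that their proof works in $C^{r+2+\tau}$, and that the
cohomological equation suggests some form of the result in $C^{r+1+\tau}$, as
in genus one. We find that the bound on the conjugacy does hold there,
whereas the manifold structure has an intermediate threshold set by the
Lyapunov spectrum.

The local theorem was extended to other combinatorics in \cite{FMM}. Much of
the later work concerns conjugacies of class $C^1$ or slightly better.
Ghazouani \cite{G} constructed the local $C^1$ class of hyperbolic periodic
exchanges. Ghazouani and Ulcigrai \cite{GU1,GU2} proved exponential
convergence of renormalization and $C^{1+\alpha}$ regularity for linearizable
maps, and rigidity in genus two; see also \cite{BT}. Goncharuk, Gorbovickis
and Yampolsky \cite{GGY} recently constructed local stable manifolds in
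spaces of analytic exchanges. We know of no earlier global result for
$r\ge2$ in higher genus, nor of any lower bound of the kind in Theorem
\ref{t:sharp}.

Several of our tools are borrowed. The use of the Schwarzian derivative is
due to Herman \cite{H2}, and that of its primitive to \cite{MMY2}.
Section \ref{s:damp} is a version of the convergence arguments of
\cite{CS,GU1} that is uniform on bounded sets, and (D3) is modeled on the
Diophantine condition of \cite{GU1}. Section \ref{s:lin} follows the method
of \cite{MMY1,MY} for the cohomological equation, whose obstructions were
discovered by Forni \cite{F1}. Sharp H\"older estimates of this kind appear
in \cite{FK}, and the function $\Psi$ of Section \ref{s:sharp} is a relative
of the functionals of \cite{Bu}. Contracting in a weak norm on a ball of a
strong norm is a classical device for quasilinear equations.

We do not treat the borderline value $k=r+2-\theta_*$ or the case $r=1$.
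Our hypotheses, though of full measure, are stronger than the restricted Roth
type condition of \cite{MMY2}, and we do not know whether (D3) can be
dropped. It would also be interesting to know whether $\cC^{k,r}$ is a
locally flat topological submanifold below the threshold.

\section{Linear estimates}\label{s:lin}

We assume (D1)--(D3) from now on. Write $L\psi:=\psi\circ T_0-\psi$, and let
$C^a_\pw$ be the space of functions of class $C^a$ on the closure of each
$I_\alpha$. Let $\cP_j$ be the piecewise polynomials of degree at most $j$.
The letter $\e$ denotes an arbitrarily small positive number, which may
change from line to line and on which constants may depend.

\subsection{Preliminary estimates}\label{s:prelim}

Form a graph whose $2d$ {\it vertices} are $0$, $1$ and the singularities of
$T_0^{\pm1}$, with an edge from each endpoint of each $I_\alpha$ to the
corresponding endpoint of $T_0I_\alpha$. It is a union of $s$ cycles.
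The {\it boundary} $\partial\varphi\in\R^s$ of $\varphi\in C^0_\pw$ is
obtained by summing the endpoint values of $\varphi$ over the edges of each
cycle, with sign $+$ at right endpoints and $-$ at left endpoints.
We use the following facts \cite[\S3.1]{MMY2}.
One has $\partial L\psi=0$ for $\psi\in C^0(I)$, and
$\partial\Sigma_n\varphi=\partial\varphi$. The components of
$\partial\varphi$ sum to $\int D\varphi$. On $\cP_0$, $\partial$ has kernel
$H$ and its image is the hyperplane of zero sum, so $\partial$ maps $\cP_1$
onto $\R^s$.

Since $\det B_j=1$ and $\sum\vartheta_i=0$, Cramer's rule and (D2) give
\begin{equation}\label{green}
\|\pi_iB_j^{-1}\|\le C\ell_j^{\vartheta_i-\e},\qquad
\|G_i(n,j)\|\le C\ell_j^{\vartheta_i-\e}\ell_n^{-\vartheta_i-\e}.
\end{equation}
In particular, $|B_nv|\ge c\ell_n^{-\vartheta_i+\e}$ whenever $\pi_iv\ne0$.
As $\Sigma_n$ preserves integrals, the vectors $e_2,\dots,e_d$ have mean
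zero, and so span the functions of mean zero in $\cP_0$.
As $\Sigma_nL\psi=\psi\circ T_0^{(n)}-\psi$, the vector $Lx$ is a nonzero
multiple of $e_d$. Note also that $\ell_{n+1}\ge\ell_n/2$.

\begin{lemma}\label{l:correct}
Let $\mu\in\R$ and $\varphi\in C^0_\pw$, $\|\varphi\|_0\le M$. Suppose that,
for every $n$, $\Sigma_n\varphi$ oscillates by at most $M\ell_n^\mu$ on each
$I^{(n)}_\alpha$. Then there is $v\in\cP_0$ with $|v|\le CM$ and
$\|\Sigma_n(\varphi-v)\|_0\le CM\ell_n^{\mu-\e}$.
If $\partial\varphi=0$, we may take $v\in H$.
\end{lemma}

\begin{proof}
Choose $v_n\in\R^d$ within $CM\ell_n^\mu$ of $\Sigma_n\varphi$. If
$\partial\varphi=0$, choose it in $B_nH$, the kernel of $\partial$ at level
$n$. This can be done with $C$ independent of $n$, since only finitely many
combinatorial types occur. Then
$\rho_j:=v_j-B_jB_{j-1}^{-1}v_{j-1}=O(M\ell_j^\mu)$. The sequence
$$
\tilde v_n:=\sum_{\vartheta_i+\mu\le0}\ \sum_{1\le j\le n}G_i(n,j)\rho_j
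-\sum_{\vartheta_i+\mu>0}\ \sum_{j>n}G_i(n,j)\rho_j
$$
obeys the same recursion as $v_n$, and is $O(M\ell_n^{\mu-\e})$ by
\eqref{green} and (D1). Thus $v_n-\tilde v_n=B_nv$, with
$v:=v_0-\tilde v_0$.
\end{proof}

\begin{lemma}\label{l:osc}
Let $\varphi\in C^1_\pw$ and $\sum_n\|\Sigma_n\varphi\|_0<\infty$. Then
$\varphi=L\psi$ for some $\psi\in C^0(I)$, unique up to a constant. One has
$\osc_I\psi\le2\sum_n\|\Sigma_n\varphi\|_0$ and, on each floor $F$ of level
$n$,
\begin{equation}\label{osc}
\osc_F\psi\le2\sum_{j\ge n}\|\Sigma_j\varphi\|_0
+2\ell_n\sum_{j<n}\|\Sigma_jD\varphi\|_0 .
\end{equation}
If $\|\Sigma_j\varphi\|_0+\ell_j\|\Sigma_jD\varphi\|_0\le M\ell_j^a$ for all
$j$, with $0<a\le1$, then $\|\psi-\psi(0)\|_{a-\e}\le CM$.
\end{lemma}

\begin{proof}
After removing at most one step at each end, an orbit segment of $T_0^{(j)}$
becomes an orbit segment of $T_0^{(j+1)}$. Hence every orbit segment of
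$T_0^{(n)}$ splits into steps of the maps $T_0^{(j)}$, $j\ge n$, with at most
two steps for each $j$. So the Birkhoff sums of $\varphi$ are bounded.
A function in $C^0_\pw$ with bounded Birkhoff sums is the coboundary of a
continuous function, by the Gottschalk--Hedlund theorem in the form of
\cite[\S3]{MMY2}. Minimality gives uniqueness, and also
$\osc_{I^{(n)}}\psi\le2\sum_{j\ge n}\|\Sigma_j\varphi\|_0$.

If $F=T_0^iI^{(n)}_\alpha$, the derivative of $\psi\circ T_0^i-\psi$ on
$I^{(n)}_\alpha$ is a Birkhoff sum of $D\varphi$ involving only steps of
level $j<n$. This proves \eqref{osc}. Finally, given nearby $x,y$, let $n$ be
the last level at which all floors have length at least $|x-y|$. Then $x,y$
lie in equal or adjacent floors, and $\ell_n\le C|x-y|^{1-\e}$ by (D1).
\end{proof}

\begin{corollary}[\cite{Zo2}]\label{c:dev}
If $\varphi\in C^1_\pw$ has mean zero, its Birkhoff sums of length $q$ are
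bounded by $Cq^{\theta_2+\e}\|\varphi\|_1$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{l:correct} with $\mu=0$. Then $v$ has mean zero, so
$\|\Sigma_n\varphi\|_0\le C\ell_n^{-\theta_2-\e}\|\varphi\|_1$. By (D1), the
splitting of a segment of length $q$ involves only levels with
$\ell_n\ge cq^{-1-\e}$.
\end{proof}

\subsection{The cohomological equation}

The point of the next result is that one solution operator serves on both
sides of the integer $m$.

\begin{proposition}\label{p:coh}
For each integer $m\ge0$ there is a space $\Gamma_m\subset\cP_{m+1}$ of
dimension $g+s+m(d-1)$ with the following property. Let
$m-\theta_*<b<a<m+\theta_*$ and $b\ge0$. Every $\varphi\in C^{a+1}_\pw$ has a
unique decomposition
$$
\varphi=LK\varphi+\Pi\varphi
$$
with $K\varphi\in C^b(I)$, $K\varphi(0)=0$, $\Pi\varphi\in\Gamma_m$ and
$\partial D^m(\varphi-\Pi\varphi)=0$. The last condition is automatic if
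$b\ge m$. The linear operators $K$, $\Pi$ do not depend on $a,b$, and
$$
\|K\varphi\|_b+|\Pi\varphi|\le C\|\varphi\|_{a+1}.
$$
\end{proposition}

\begin{proof}
{\it (i) (Solution modulo polynomials)}
Suppose first that $0<a<1$. On $I^{(n)}_\alpha$, the function
$\Sigma_nD\varphi$ oscillates by at most
$$
q^{(n)}_\alpha|I^{(n)}_\alpha|^a\|\varphi\|_{a+1}
\le C\ell_n^{a-1-\e}\|\varphi\|_{a+1}.
$$
By Lemma \ref{l:correct}, after subtracting an element of $\cP_1$ from
$\varphi$ we have $\Sigma_nD\varphi=O(\ell_n^{a-1-\e})$. By the same lemma,
after subtracting an element of $\cP_0$ we have also
$\Sigma_n\varphi=O(\ell_n^{a-\e})$. Lemma \ref{l:osc} then gives, for the
original $\varphi$,
\begin{equation}\label{modpoly}
\varphi=L\psi+\chi,\qquad \|\psi\|_{a-\e}+|\chi|\le C\|\varphi\|_{a+1},
\end{equation}
with $\chi\in\cP_1$. If $\partial D\varphi=0$, we may take $D\chi\in H$.

For $a$ as in the statement, we may assume $a\neq m$ by lowering $a$ slightly.
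If $a>m$, apply the above to $D^m\varphi$ and integrate. If $a<m$, first
subtract an element of $\cP_{m+1}$ so that $\partial D^m\varphi=0$, then
apply the above to $D^{m-1}\varphi$ and integrate. In both cases we obtain
\eqref{modpoly} with $\chi\in\cP_{m+1}$ and $\partial D^m(\varphi-\chi)=0$.

{\it (ii) (Piecewise affine data)}
Let $\chi\in\cP_1$ and $\partial\chi=0$. Then $D\chi$ has mean zero, so
$\Sigma_nD\chi=O(\ell_n^{-\theta_2-\e})$. Apply Lemma \ref{l:correct} with
$\mu=1-\theta_2-\e$, and let $\chi_u$ be the $E^u$ component of $v\in H$.
Then $\Sigma_n(\chi-\chi_u)=O(\ell_n^{\theta_*-\e})$, and hence
\begin{equation}\label{affine}
\chi=L\eta+\chi_u,\qquad\eta\in C^{\theta_*-\e}(I),\quad\chi_u\in E^u .
\end{equation}
No nonzero element of $E^u$ is the coboundary of a bounded function. So
$\chi_u$ is unique, and the coboundaries of continuous functions have
codimension $g+s$ in $\cP_1$.

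Let $\cP^0:=\cP_{m+1}\cap L(C^m(I))$. Applying \eqref{affine} to $m$th
derivatives, we see that the functions $\psi\in C^m(I)$ with
$L\psi\in\cP_{m+1}$ belong to $C^{m+\theta_*-\e}$, and form a space of
dimension $2d-g-s+1+m$. Thus $\cP^0$ has dimension $2d-g-s+m$, and
codimension $g+s+m(d-1)$ in $\cP_{m+1}$. Let $\Gamma_m$ be a complement.
Splitting $\chi$ in \eqref{modpoly} accordingly proves existence and the
estimate.

{\it (iii) (Uniqueness)}
It suffices to show that if $\psi\in C^b(I)$, $L\psi\in\cP_{m+1}$ and
$\partial D^mL\psi=0$, then $\psi\in C^m$. After differentiating, we may
assume that $m=1$ and $1-\theta_*<b<1$. Write $DL\psi=L\eta+\chi_u$ by
\eqref{affine}, and put $\psi_1:=\psi-\int_0^x\eta$. Then $L\psi_1$ is
piecewise affine with slope $\chi_u$, and $\Sigma_nL\psi_1=O(\ell_n^b)$.
Hence $B_n\chi_u=O(\ell_n^{b-1-\e})$. Since $1-b<\theta_g$, this forces
$\chi_u=0$. Now $L\psi_1\in\cP_0$, and since $b>\theta_2$ it is a multiple of
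$e_d$, that is, of $Lx$. So $\psi_1$ is affine and $\psi\in C^1$.
Linearity and independence of $a,b$ follow from uniqueness.
\end{proof}

\section{A priori bounds}

Write $Nf:=D\log Df$ and $Sf:=DNf-\frac12(Nf)^2$. For
$h\in\mathrm{Diff}_+^2(I)$, put
$$
u:=\log Dh-\log Dh(0),\qquad
\cI(u)(x):=\frac12\int_0^x\!\!\int_0^y(Du)^2,\qquad Q:=u-\cI(u).
$$
Thus $D^2Q=Sh$ in the sense of distributions. If
$T=hT_0h^{-1}\in\cX^3$, the chain rule gives, on each $I_\alpha$,
\begin{align}
Lu&=\varphi:=\log DT\circ h,\label{first}\\
D^2LQ&=\Phi:=(ST\circ h)(Dh)^2.\label{third}
\end{align}
Equation \eqref{first} will control the size of $h$, and \eqref{third} its
regularity.

In this section $T$ ranges over a bounded subset of $\cC^{k,r}$, with
$k>r+1\ge3$. Constants depend on this subset, but not on $T$ or $h=h_T$.

\subsection{Nonlinear damping estimate}\label{s:damp}

Let $T^{(n)}=hT_0^{(n)}h^{-1}$ be the induced map, with profiles
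$f^{(n)}_\alpha$. The floors of $T$ are the images under $h$ of those of
$T_0$. Let $\Delta_n$ be their maximal length at level $n$, and put
$V_n:=\int|NT^{(n)}|$. By the chain rule, $V_n$ is nonincreasing, and the
iterates of $T$ along a tower have distortion at most $e^{V_0}$.

\begin{lemma}\label{l:slave}
For all $n$,
$$
\|\log DT^{(n)}\|_0\le C\Big(V_n+\|G(n,0)\|
+\sum_{j\ge1}\|G(n,j)\|\,V_{j-1}\Big).
$$
\end{lemma}

\begin{proof}
By \eqref{first}, $\Sigma_n\varphi=\log DT^{(n)}\circ h$ has zero boundary.
Its oscillation on each interval is at most $V_n$. As in Lemma
\ref{l:correct}, it is within $CV_n$ of some $v_n\in B_nH$, and
$\rho_j=O(V_{j-1})$. We claim that
$$
v_n=G(n,0)v_0+\sum_{j\ge1}G(n,j)\rho_j .
$$
The difference of the two sides has the form $B_nv$ with $v\in E^u$.
The right side is $O(\ell_n^{-\e})$. The left side is bounded in $n$, with a
bound that may depend on $h$, since $\|\Sigma_n\varphi\|_0\le2\|u\|_0$.
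Hence $v=0$.
\end{proof}

\begin{proposition}\label{p:damp}
There are $\sigma>0$ and $C$ such that
\begin{equation}\label{damp}
\|\log Dh\|_\sigma\le C,\qquad
\|\Sigma_nD\varphi\|_0\le C\ell_n^{\sigma-1}.
\end{equation}
\end{proposition}

\begin{proof}
{\it (i) (Decay of the mesh)}
By Lemma \ref{l:slave} and (D3), $\|\log DT^{(n)}\|_0\le C$ for
$n_i\le n\le n_i''$. Each interval of continuity of $T^{(n_i')}$ is a union
of boundedly many images of the intervals of level $n_i''$, and every label
occurs among these images. So the intervals of level $n_i'$ have comparable
lengths. In the same way, each interval of level $n_i$ is a union of
boundedly many images of those of level $n_i'$, in which every label occurs.
Each of these images occupies a proportion at least $c>0$ of the interval.
Bounded distortion carries this to all floors. Therefore
$\Delta_{n_{i+1}}\le(1-c)\Delta_{n_i}$, with a smaller $c$.

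{\it (ii) (Decay of the nonlinearity)}
Let $f=f^{(n)}_\alpha$. By the chain rule for the Schwarzian and bounded
distortion, $\|Sf\|_0\le C\sum|F|^2\le C\Delta_n$, where $F$ runs over the
floors of the tower. Since $D(Nf/\sqrt{Df})=Sf/\sqrt{Df}$, we get
\begin{equation}\label{moeb}
Nf=\nu^n_\alpha\,\frac{\sqrt{Df}}{\int_0^1\sqrt{Df}}+O(\Delta_n),\qquad
\nu^n_\alpha:=\int_0^1Nf .
\end{equation}
In particular, $V_n=|\nu^n|_{1}+O(\Delta_n)$, where $|\cdot|_1$ is the sum of
the absolute values of the coordinates. Also $\sum_\alpha\nu^n_\alpha=0$,
because $\partial\Sigma_n\varphi=0$.

The number $\nu^{n_i'}_\beta$ is the integral of $NT^{(n_i)}$ over the images
labeled $\beta$ in step (i). By \eqref{moeb},
$$
\nu^{n_i'}=A\nu^{n_i}+O(\Delta_{n_i}),
$$
where the matrix $A$ has column sums $1$ and entries at least $c>0$. Such a
matrix contracts $|\cdot|_1$ by the factor $1-dc$ on vectors of zero sum.
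This gives the damping inequality
$$
V_{n_{i+1}}\le V_{n_i'}\le(1-dc)V_{n_i}+C\Delta_{n_i}.
$$
So $V_{n_i}$ and $\Delta_{n_i}$ decay exponentially in $i$. By (D3) and
\eqref{moeb}, for some $0<\sigma<\theta_g$,
$$
V_n+\max_\alpha\|Nf^{(n)}_\alpha\|_0\le C\ell_n^\sigma .
$$

{\it (iii) (Bound on the conjugacy)}
Lemma \ref{l:slave} and \eqref{green} now give
$\|\Sigma_n\varphi\|_0\le C\ell_n^{\sigma-\e}$. By Lemma \ref{l:osc},
$\osc_I\log Dh\le C$, so $Dh$ is bounded above and below. On
$I^{(n)}_\alpha$ it follows that
$$
|\Sigma_nD\varphi|\le C\|Nf^{(n)}_\alpha\|_0/|I^{(n)}_\alpha|
\le C\ell_n^{\sigma-1-\e}.
$$
Apply Lemma \ref{l:osc} once more, and decrease $\sigma$.
\end{proof}

\subsection{Bounds on higher derivatives}

The second derivative is the critical one. Indeed, the term $\cI(u)$ is
quadratic in $Nh$, and there is no smallness with which to absorb it.
We absorb it instead by working at a scale that depends on $h$.

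\begin{proposition}\label{p:C2}
$M:=\|Nh\|_0\le C$.
\end{proposition}

\begin{proof}
We may assume $M\ge1$ and $\sigma<\min(\theta_*,k-3)$. Put
$$
R:=DQ=Nh-\frac12\int_0^x(Nh)^2\in C^0(I).
$$
By \eqref{third} and \eqref{damp}, $LR=\varphi_1+\chi$ with
$\|\varphi_1\|_{1+\sigma}\le C$ and $\chi\in\cP_0$. Apply Proposition
\ref{p:coh} with $m=0$. Then $\Pi\chi=-\Pi\varphi_1=O(1)$. The kernel of
$\Pi$ on $\cP_0$ is $E^s$, so $\chi=\chi_s+O(1)$ with $\chi_s\in E^s$.
Therefore
$$
\|R-R(0)-K\chi_s\|_0\le C .
$$
For $x\in I^{(n)}$ we have
$$
R(T_0^{(n)}x)-R(x)=\Sigma_nD\varphi(x)
-\frac12\int_x^{T_0^{(n)}x}(Nh)^2,
$$
and so $|B_n\chi_s|\le C(\ell_n^{\sigma-1}+\ell_nM^2)$. By \eqref{osc} and
\eqref{green}, on every floor $F$ of level $n$,
$$
\osc_FK\chi_s\le2\sum_{j\ge n}|B_j\chi_s|\le C\ell_n^{-\e}|B_n\chi_s| .
$$
Moreover $\osc_FNh\le\osc_FR+\ell_nM^2$, and the mean of $Nh$ over $F$ is
$O(|F|^{\sigma-1})$ by \eqref{damp}. Hence, for every $n$,
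$$
M\le C\ell_n^{-\e}\big(\ell_n^{\sigma-1}+\ell_nM^2\big).
$$
Choose $\ell_n$ within a factor $2$ of $M^{-2/(2-\sigma)}$. We obtain
$M\le CM^{(2-2\sigma+2\e)/(2-\sigma)}$, and the exponent is less than $1$ for
small $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bound}]
Let $\kappa_0:=\min(\theta_*,k-r-1)$. We show by induction on
$m=0,\dots,r-1$ that $\|u\|_{m+\kappa}\le C$ for all $0<\kappa<\kappa_0$.
The case $m=0$ follows from Proposition \ref{p:C2}.

Let $1\le m\le r-1$ and $\kappa<\kappa'<\kappa_0$. By the inductive
hypothesis, $\Phi$ is bounded in $C^{m-1+\kappa'}_\pw$. As $\|LQ\|_0\le C$,
\eqref{third} bounds $LQ$ in $C^{m+1+\kappa'}_\pw$. We know that
$Q\in C^m(I)$, because $h\in C^r$. So $Q=KLQ$ by Proposition \ref{p:coh}, and
$\|Q\|_{m+\kappa}\le C$. Also $\|\cI(u)\|_{m+\kappa}\le C$, by Proposition
\ref{p:C2} if $m=1$ and by the inductive hypothesis if $m\ge2$. This
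completes the induction.

Closedness and continuity follow from the Arzel\`a--Ascoli theorem and the
uniqueness of $h_T$.
\end{proof}

\begin{corollary}\label{c:lin}
For $T\in\cC^{k,r}$ near $T_0$, one has
$\|h_T-\id\|_{r+\kappa}\le C\|T-T_0\|_k$.
\end{corollary}

\begin{proof}
Let $m=r-1$. Since $LQ=\varphi-L\cI(u)$, the last step above gives
$$
\|u\|_{m+\kappa}\le C\big(\|\Phi\|_{m-1+\kappa'}+\|\varphi\|_0
+\|u\|_m^2\big)\le C\|T-T_0\|_k+C\|u\|_m^2 .
$$
The last term can be absorbed, because $\|u\|_m\to0$ as $T\to T_0$.
\end{proof}

\section{Existence of the global stable manifold}\label{s:man}

Let $k>r+2-\theta_*$ and $m:=r-1$. Let $K,\Pi$ be the operators of
Proposition \ref{p:coh} for this $m$. Fix $\tau\in(1-\theta_*,1)$ with
$k_+:=r+1+\tau<k$, and then exponents
$$
1-\tau<\beta_0<\beta_1<\beta_2<\beta_3<\theta_*,\qquad
r+1-\beta_0<k_-<r+\tau .
$$
Note that $\tau>\theta_*$. The {\it strong norms} are $\|T\|_{k_+}$ and
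$\|u\|_{m+\beta_2}$. The {\it weak norms} are $\|T\|_{k_-}$ and
$\|u\|_{m-\beta_1}$. We work in $\cX^{k_+}$, and restrict to $\cX^k$ at the
end.

\subsection{Reduced equations}

A function $u\in C^m(I)$ with $u(0)=0$ determines
$h=\int_0^xe^u/\int_0^1e^u\in\mathrm{Diff}^r_+(I)$. Let $\hat h_\alpha$ and
$\check h_\alpha$ be the maps from $\bar I_\alpha$ onto $[0,1]$ obtained from
$h$ and $h\circ T_0$ by rescaling their images affinely. For any
$T\in\cX^{k_+}$, define
$$
\Phi(T,u):=(Sf_\alpha\circ\hat h_\alpha)(D\hat h_\alpha)^2
\quad\text{on }I_\alpha .
$$
This agrees with \eqref{third} when $h$ is a conjugacy. Let $J$ denote double
integration from the left endpoint of each $I_\alpha$, and let $c_\alpha$ be
the midpoint of $I_\alpha$. Let $\cM(T,u)\in\R^{3d-2}$ collect the quantities
$$
|h(I_\alpha)|-\lambda^t_\alpha,\qquad|h(T_0I_\alpha)|-\lambda^b_\alpha,
\qquad\check h_\alpha(c_\alpha)-f_\alpha(\hat h_\alpha(c_\alpha)).
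$$
The dimension is $3d-2$ because each of the first two families has zero sum.
With an auxiliary unknown $\chi\in\cP_1$, consider the system
\begin{equation}\label{system}
\begin{gathered}
u=\cG(T,u,\chi):=\cI(u)+K(J\Phi(T,u)+\chi),\\
\Pi(J\Phi(T,u)+\chi)=0,\qquad\cM(T,u)=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:equiv}
One has $T=hT_0h^{-1}$ if and only if \eqref{system} holds for some $\chi$,
and then $\chi=LQ-J\Phi$. More generally, if $E:=LQ-J\Phi-\chi$ belongs to
$C^2_\pw$, then
\begin{equation}\label{defect}
\|\check h_\alpha-f_\alpha\circ\hat h_\alpha\|_0\le C(\|E\|_2+|\cM|),
\end{equation}
with $C$ uniform for bounded $T$ and $u$.
\end{lemma}

\begin{proof}
Necessity follows from \eqref{third} and Proposition \ref{p:coh}.
Sufficiency follows from \eqref{defect}, since
$E=L(u-\cG)-\Pi(J\Phi+\chi)$.

To prove \eqref{defect}, put $H_1=\check h_\alpha$,
$H_2=f_\alpha\circ\hat h_\alpha$ and $p=H_1\circ H_2^{-1}$. Then
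$SH_1-SH_2=D^2E$ in the sense of distributions. So
$NH_1-NH_2=(Np\circ H_2)DH_2$ is $C^1$. Hence $p$ is $C^3$, and
$(Sp\circ H_2)(D H_2)^2=D^2E$. The function $y=(Dp)^{-1/2}$ is bounded above and
below, and solves $D^2y=-\frac12(Sp)y$. It is therefore affine up to
$O(\|E\|_2)$. So $p$ is within $O(\|E\|_2)$ of a M\"obius diffeomorphism of
$[0,1]$ of bounded distortion. This M\"obius map fixes $0$ and $1$, and moves
the interior point $H_2(c_\alpha)$ by $O(\|E\|_2+|\cM|)$. It is thus equally
close to the identity.
\end{proof}

\subsection{Estimates in two norms}

Differentiating $\Phi$ with respect to $u$ costs one derivative of $Sf$, so
that no Lipschitz bound for $\cG$ is available in the strong norm. We use the
following substitute.

Say that a map $\mathcal F$ into a Banach space $Y$ has the {\it mean value
property} if, on strongly bounded sets,
$$
\mathcal F(p_1)-\mathcal F(p_2)=A(p_1,p_2)(p_1-p_2),
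$$
where the linear operators $A(p_1,p_2)$ are uniformly bounded from the weak
norms to $Y$, and depend continuously in operator norm on $(p_1,p_2)$ for the
weak norms. Such a map is $C^1$ from the strong norms to $Y$, with derivative
$A(p,p)$.

\begin{proposition}\label{p:two}
On strongly bounded sets, $\cG$ is bounded in $C^{m+\beta_3}$. It has the
mean value property as a map into $C^{m-\beta_0}$. The finite-dimensional
maps $\Pi(J\Phi+\chi)$ and $\cM$ have this property as well.
\end{proposition}

\begin{proof}
The term $J\Phi$ is bounded in $C^{m+1+\tau}_\pw$, and $\cI(u)$ is bounded in
$C^{m+1}$. So the first assertion follows from Proposition \ref{p:coh}.

Write $\delta$ for differences. We have
$\delta\cI=\frac12\iint D(u_1+u_2)\,D\delta u$. If $m\ge2$, this is bounded
in $C^m$ by $C\|\delta u\|_{m-\beta_1}$. If $m=1$, the inner integral is the
Young integral \cite{Yo} of a $C^{\beta_2}$ function against a
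$C^{1-\beta_1}$ function, and the same bound holds because
$\beta_2>\beta_1$.

The maps $u\mapsto h,\hat h_\alpha,\check h_\alpha$ are smooth from
$C^{m-\beta_1}$ to $C^{r-\beta_1}$, which takes care of $\cM$.
Fix $a$ with $m-\beta_0<a<k_--2$, so that $r-2<a<r-2+\tau$. By Proposition
\ref{p:coh}, it remains to prove the mean value property for the primitive
$\int\Phi$, as a map into $C^a_\pw$.

Drop the index $\alpha$, and let $W:=Nf-\frac12\int_0^x(Nf)^2$, a primitive
of $Sf$. Then $\Phi=D\hat h\,D(W\circ\hat h)$. Integrating by parts, with all
integrals and brackets taken from the left endpoint of $I_\alpha$ to $x$, we
find
$$
\delta\!\int\!\Phi=\int\delta(D\hat h)\,D(W_1\circ\hat h_1)
+\Big[D\hat h_2\,\delta(W\circ\hat h)\Big]
-\int D^2\hat h_2\,\delta(W\circ\hat h),
$$
where
$$
\delta(W\circ\hat h)=\delta W\circ\hat h_1
+\delta\hat h\int_0^1Sf_2\circ(\hat h_2+t\,\delta\hat h)\,dt .
$$
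Here $\delta W$ is a linear expression in $\delta f$, bounded in $C^{k_--2}$
by $C\|\delta f\|_{k_-}$, and $Sf_2$ is bounded in $C^{r-2+\tau}$. Thus
$\|\delta(W\circ\hat h)\|_a$ is controlled by the weak norms. So are the
$C^{r-2}$ norms of the two integrands in $\delta\int\Phi$, and hence
$\|\delta\int\Phi\|_a$.

In all these formulas, each coefficient is bounded in a H\"older norm
strictly higher than the one used. The same is true of $\delta W$ in the
composition $\delta W\circ\hat h_1$. Continuity in operator norm therefore
follows by interpolation.
\end{proof}

\subsection{The implicit fixed-point scheme}

\begin{proof}[Proof of Theorem \ref{t:manifold} in $\cX^k$]
Fix $T_*\in\cC^{k,r}$, and let $(u_*,\chi_*)$ be the corresponding solution
of \eqref{system}.

{\it (i) (Elimination of the infinite-dimensional part)}
Let $P$ be the Bernstein polynomial operator of large degree. It maps
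functions vanishing at $0$ into a finite-dimensional space $Z$ of polynomials
vanishing at $0$. These operators are uniformly bounded on each $C^b(I)$, and
converge to the identity uniformly on compact subsets of $C^0(I)$. By
interpolation, $\|1-P\|_{C^b\to C^{b'}}\to0$ as the degree increases,
whenever $b'<b$.

Write $u=u_*+z+w$, with $z\in Z$. The equation $u=\cG$ is equivalent to the
pair $z=P(\cG-u_*)$ and
\begin{equation}\label{weq}
w=(1-P)\big(\cG(T,u_*+z+w,\chi)-u_*\big).
\end{equation}
Let $(T,\chi)$ range over a bounded neighborhood of $(T_*,\chi_*)$, and let
$\|z\|_{m+\beta_2}\le1$. The ball $\{w:\ w(0)=0,\ \|w\|_{m+\beta_2}\le1\}$ is
complete in the weak norm. By Proposition \ref{p:two}, $\cG$ gains regularity
relative to both norms. So, for $P$ of large degree, the right side of
\eqref{weq} maps this ball into itself and contracts the weak norm by a
factor $1/2$.

Let $w=\cW(T,z,\chi)$ be the fixed point. Subtracting two copies of
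\eqref{weq} and solving for $\delta w$ by a Neumann series, we see that $\cW$
has the mean value property with values in $C^{m-\beta_1}$. Substituting it
in \eqref{system} leaves finitely many equations,
$$
F(T,z,\chi):=\big(u-\cG,\ \Pi(J\Phi+\chi),\ \cM\big)=0
\quad\text{in }Z\times\Gamma_m\times\R^{3d-2},
$$
and $F$ has the mean value property. The derivatives below are taken at
$(T_*,0,\chi_*)$.

{\it (ii) ($D_{z,\chi}F$ is injective)}
Let $(\dot z,\dot\chi)$ lie in the kernel. Along the line
$(T_*,t\dot z,\chi_*+t\dot\chi)$ we have $F=o(t)$. The function $E$ of Lemma
\ref{l:equiv} is then a piecewise polynomial of bounded degree and size
$o(t)$. By \eqref{defect}, $h_t\circ T_0-T_*\circ h_t=o(t)$ at interior points
of each $I_\alpha$. Differentiating, we find that the continuous function
$\dot h/Dh_*$ is $T_0$-invariant. It vanishes at $0$, so $\dot h=0$.
Hence $\dot u=0$, $\dot\cG=0$, $\dot w=0$ and $\dot z=0$. Finally
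$K\dot\chi=0$ and $\Pi\dot\chi=0$, so that $\dot\chi=0$.

{\it (iii) ($DF$ is surjective)}
Let $(\zeta,\gamma,c)\in Z\times\Gamma_m\times\R^{3d-2}$. We look for a
variation with $\dot u=0$ and
\begin{equation}\label{onto}
J\dot\Phi+\dot\chi=\gamma-L\zeta,\qquad\dot\cM=c .
\end{equation}
If $\dot f_\alpha=Y_\alpha\circ f_\alpha$, the variation of $Sf_\alpha$ is
$(D^3Y_\alpha\circ f_\alpha)(Df_\alpha)^2$. So the equation
$\dot\Phi=D^2(\gamma-L\zeta)$ prescribes $D^3Y_\alpha$ as a $C^{r-1}$
function. We may solve it with $Y_\alpha(0)=Y_\alpha(1)=0$ and any given
value at one interior point. Choosing these values, the variations of the
lengths, and $\dot\chi$ suitably, we obtain \eqref{onto}.
Then $\dot\cG=-\zeta$. The choice $\dot z=(1-P)\zeta$, $\dot w=-\dot z$
solves the linearization of \eqref{weq} and does give $\dot u=0$. Thus
$\dot F=(\zeta,\gamma,c)$.

{\it (iv) (Conclusion)}
By (ii), we can solve $\dim Z+2d$ of the equations $F=0$ for $(z,\chi)$ in
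terms of $T$. By (iii), the remaining ones take the form $\Theta(T)=0$, where
$\Theta$ is a submersion with the mean value property. Their number is
$$
\dim\Gamma_m+(3d-2)-2d=g+s-1+r(d-1)=d^*+rs .
$$
Zeros of $\Theta$ belong to $\cC^{k_+,r}$ by Lemma \ref{l:equiv}. Conversely,
if $T\in\cC^{k_+,r}$ is near $T_*$, then by Theorem \ref{t:bound} its
solution $(u,\chi)$ is strongly close to $(u_*,\chi_*)$. It is therefore the
solution just constructed, and $\Theta(T)=0$.

Since $D\Theta$ is bounded in the weak norm, it remains surjective on smooth
variations. So $\Theta$ restricts to a $C^1$ submersion on $\cX^k$.
Closedness is part of Theorem \ref{t:bound}.
\end{proof}

\subsection{Simple deformations}\label{s:simple}

Let $\mathbf j(T)$ record the lengths and the $r$-jets of the profiles at $0$
and $1$. This is an affine map of finite rank. Equivalently, it records the
positions of the vertices and the $r$-jet of $T$ along each edge of the graph
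of Section \ref{s:prelim}. Conjugation by a diffeomorphism acts on these data
through its $r$-jets at the vertices. Working around each cycle, one sees
that the orbit $\cO$ of $\mathbf j(T_0)$ consists of the data whose composite
jet around every cycle is trivial; compare \cite[\S4]{MMY2}. Thus $\cO$ is a
smooth submanifold of codimension $rs$, and
$\cC^{k,r}\subset\mathbf j^{-1}(\cO)$. Every tangent vector to $\cO$ is
produced by conjugation with the flow of a smooth vector field.

\begin{proof}[Proof of Theorem \ref{t:manifold} in $\cX^k_{\rm s}$]
Let $T_*\in\cC^{k,r}\cap\cX^k_{\rm s}$. The submanifold $\cC^{k,r}$ has
codimension $d^*$ in $\mathbf j^{-1}(\cO)$, so $D\Theta$ has rank $d^*$ on
the tangent space of the latter. Let $e$ belong to this tangent space. Choose
a curve of smooth conjugates of $T_*$ whose velocity $e'$ satisfies
$D\mathbf j\,e'=D\mathbf j\,e$. This curve is continuous in $C^{k_+}$ and
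differentiable in $C^{r+\tau}$, so the mean value property gives
$D\Theta\,e'=0$.

The difference $e-e'$ has zero length components and zero $r$-jets at the
endpoints. As $k_-<r+\tau<r+1$, it is a $C^{k_-}$ limit of smooth variations
vanishing near the endpoints. Hence $D\Theta$ has rank $d^*$ already on such
variations.

Choose a $d^*$-dimensional space $U$ of them, and $d^*$ components $\Theta'$
of $\Theta$, with $D\Theta'|_U$ invertible. Near $T_*$, the set
$\{\Theta'=0\}\cap\mathbf j^{-1}(\cO)$ is a submanifold that contains
$\cC^{k,r}$ and has the same codimension, so the two coincide. By the
implicit function theorem, $\{\Theta'=0\}$ is a $C^1$ graph with values in
$U$. Restricting this graph to $\cX^k_{\rm s}$ completes the proof.
\end{proof}

\section{Failure below the threshold}\label{s:sharp}

Now let $r+1<k<r+2-\theta_*$. We show that the tangent space to the class
cannot vary continuously at $T_0$. To do so, we test it against the
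obstruction of highest order.

\subsection{The critical obstruction}

\begin{lemma}\label{l:Psi}
There is a function $\Psi\in C^{\theta_*-\e}(I)$, for every $\e$, such that
$L\Psi\in\cP_1$, $DL\Psi\in H$, and $\Psi$ is not $C^b$ on any interval for
any $b>\theta_*$.
\end{lemma}

\begin{proof}
If $\theta_*=\theta_g$, let $L\Psi$ be a basis vector of exponent
$-\theta_g$. Otherwise, take $\chi\in\cP_1$ with slope $e_2$ and zero
boundary, which is possible because $e_2$ has mean zero, and let $\Psi=\eta$
in \eqref{affine}. In both cases
$\|\Sigma_nL\Psi\|_0\ge c\ell_n^{\theta_*+\e}$, so $\Psi\notin C^b(I)$.
By minimality, any interval contains a floor of every tower of high level.
Since $L\Psi\in\cP_1$, regularity on that interval would spread to all floors,
and hence to $I$.
\end{proof}

For $e\in C^{r+1}_\pw$, define $\cD(e):=\int_I\Psi\,D^{r+1}e$.

\begin{lemma}\label{l:vanish}
Suppose that $e=L\xi\in C^{r+1}_\pw$ with $\xi\in C^r(I)$, and that the
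$r$-jets of $e$ vanish at the endpoints of each $I_\alpha$. Then $\cD(e)=0$.
\end{lemma}

\begin{proof}
Put $\eta=D^r\xi$, $\chi=DL\Psi$ and $\chi_j=\sum_{i<j}\chi\circ T_0^i$.
Integration by parts gives $-\cD(e)=\int L\eta\,d\Psi$, a Stieltjes integral.
On $I^{(n)}_\alpha$ we have $d(\Psi\circ T_0^j)=d\Psi+\chi_j\,dx$. Splitting
the integral over the floors of level $n$ and summing by parts in $j$, we get
$$
-\cD(e)=\int_{I^{(n)}}\Sigma_nL\eta\,d\Psi
+\int_{I^{(n)}}(\eta\circ T_0^{(n)})\,B_n\chi\,dx
-\int_I(\eta\circ T_0)\,\chi\,dx .
$$
The first term tends to zero, since $\Sigma_nL\eta$ has bounded supremum and
total variation, while $\osc_{I^{(n)}}\Psi\to0$. The second tends to zero
because $\chi$ is $0$ or $e_2$.

For the third, note that $D^{r-1}\xi$ takes the same value at both ends of
each edge. So it has a constant value $y_{\mathfrak c}$ on each cycle
$\mathfrak c$. The integral is then
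$\sum_{\mathfrak c}y_{\mathfrak c}(\partial\chi)_{\mathfrak c}$, which
vanishes since $\chi\in H$.
\end{proof}

\begin{lemma}\label{l:tower}
There is $\phi\in C_c^\infty(0,1)$ with the following property. For each
small $\e>0$ there are arbitrarily small $\delta>0$ and disjoint intervals
$J_j=(x_j,x_j+\delta)$, $0\le j\le q$, such that $T_0$ translates $J_j$ onto
$J_{j+1}$ without meeting a singularity,
$c\delta^{-1+\e}\le q\le\delta^{-1}$, and
\begin{equation}\label{lower}
\Big|\int_0^1\Psi(x_0+\delta y)D^{r+2}\phi(y)\,dy\Big|
\ge\delta^{\theta_*+\e}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\rho\in C_c^\infty(0,1)$ of integral $1$ whose moments of orders
$1,\dots,r+1$ vanish. Then $2\rho(2y)-\rho(y)=D^{r+2}\phi(y)$ for some
$\phi\in C_c^\infty(0,1)$. Put
$M_\delta\Psi(x):=\int\Psi(x+\delta y)\rho(y)\,dy$. The integral in
\eqref{lower} is $(M_{\delta/2}-M_\delta)\Psi(x_0)$. On $[0,1/2]$,
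$$
\Psi=M_{1/4}^2\Psi+\sum_{\delta=2^{-i},\,i\ge2}
(M_{\delta/2}+M_\delta)(M_{\delta/2}-M_\delta)\Psi .
$$
Suppose that \eqref{lower} failed on all short intervals, and put
$b=\theta_*+\e$. The terms of the sum would be $O(\delta^b)$, with
derivatives $O(\delta^{b-1})$. Then $\Psi$ would be $C^b$ on $[0,1/2]$,
contrary to Lemma \ref{l:Psi}. So \eqref{lower} holds on arbitrarily short
intervals $J'$.

Let $\delta=|J'|$ and $q=\lfloor\delta^{-1+\e}\rfloor$. By the last bound in
(D1), for small $\delta$ the interval $J'$ cannot meet a singularity within
$3q$ steps both forward and backward. So it is the first or last of a chain
of translates $J_0,\dots,J_{3q}$. The integral in \eqref{lower} is the same
for each of them, because $L\Psi\in\cP_1$.

If $J_0,\dots,J_q$ were not disjoint, $J_0$ would meet $J_j$ for some
$1\le j\le q$. For $x\in J_0$, the points $x$, $T_0^jx$, $T_0^{2j}x$ would
then lie within $2\delta$ of each other. Let $n$ be the last level at which
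all floors are longer than $2\delta$. For generic $x$, two of these points
lie in the same floor of level $n$. By (D1) this gives
$2q\ge\min_\alpha q^{(n)}_\alpha\ge c\delta^{-1+\e/2}$, which is false for
small $\delta$.
\end{proof}

\subsection{Discontinuity of the tangent space}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
If $\cC^{k,r}$ were a $C^1$ submanifold near $T_0$, the map
$\mathbf j:\cC^{k,r}\to\cO$ would be a submersion at $T_0$, by Section
\ref{s:simple}. Its fiber through $T_0$ would then be a $C^1$ submanifold
too. So let $\cC'$ be either this fiber or $\cC^{k,r}\cap\cX^k_{\rm s}$, and
suppose that $\cC'$ is a $C^1$ submanifold near $T_0$.

We use $T-T_0\in C^k_\pw$ as a coordinate. Tangent vectors to $\cC'$ have
zero $r$-jets at the endpoints. Every tangent vector at $T_0$ has the form
$L\xi$ with $\xi\in C^r(I)$. Indeed, along a $C^1$ curve $T_t$ in $\cC'$,
Corollary \ref{c:lin} shows that $(h_t-\id)/t$ has a limit point $\xi$ in
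$C^r$, and we may pass to the limit in $T_t\circ h_t=h_t\circ T_0$.

Fix a smooth $\xi\not\equiv0$ vanishing near all vertices. Conjugating by its
flow shows that $L\xi$ is tangent to $\cC'$ at $T_0$. Fix also a small $\e$.

{\it (i) (An oscillating conjugacy)}
Take the towers of Lemma \ref{l:tower}, with $\delta\to0$. Define
$$
a_0=0,\qquad a_{j+1}-a_j=\frac1q\big(\xi(x_j)-\bar\xi\,\big),\qquad
\bar\xi:=\frac1q\sum_{j<q}\xi(x_j).
$$
Then $a_q=0$ and $a_j=O(1)$. Put $A:=\delta^{k-2+2\e}$, and let
$$
h(x_j+\delta y):=x_j+\delta\big(y+Aa_j\phi(y)\big),\qquad0\le y\le1,
$$
with $h=\id$ off the tower. This is a smooth diffeomorphism, equal to the
identity near the vertices, and $h\to\id$ in $C^{2+\e}$.
The simple deformation $T=hT_0h^{-1}$ equals $T_0$ off the tower. On $J_j$,
in the variable $y$, it is
$$
\id+A(a_{j+1}-a_j)\,\phi\circ(\id+Aa_j\phi)^{-1}.
$$
Hence $\|T-T_0\|_k\le CAq^{-1}\delta^{1-k}\le C\delta^\e\to0$.

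Since $\cC'$ is a $C^1$ submanifold, there are tangent vectors $e$ at these
points $T$ that converge to $L\xi$ in $C^k_\pw$. Conjugation by the smooth
map $h$ is a smooth operation that preserves $\cC'$. Therefore
$$
\tilde e:=\frac{e\circ h}{Dh\circ T_0}
$$
is tangent at $T_0$, and $\tilde e=L\tilde\xi$ with $\tilde\xi\in C^r(I)$,
$\tilde\xi(0)=0$. By Lemma \ref{l:vanish},
\begin{equation}\label{bounded}
\cD(\tilde e-e)=-\cD(e)=O(1).
\end{equation}
Also $\tilde e\to L\xi$ in $C^{1+\e}_\pw$. By Proposition \ref{p:coh} with
$m=0$, it follows that $\tilde\xi\to\xi$ uniformly.

{\it (ii) (Evaluation of the obstruction)}
The function $\tilde e-e$ has compact support in $J_0\cup\dots\cup J_{q-1}$.
Since $L\Psi\in\cP_1$,
\begin{equation}\label{DU}
\cD(\tilde e-e)=\delta^{-r}\int_0^1
\big(\Psi(x_0+\delta y)-\Psi(x_0)\big)D^{r+1}U(y)\,dy,
\end{equation}
where, with $\mathsf e_j(y):=e(x_j+\delta y)$,
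$$
U(y):=\sum_{j<q}\Big(\frac{\mathsf e_j(y+Aa_j\phi(y))}
{1+Aa_{j+1}D\phi(y)}-\mathsf e_j(y)\Big).
$$
By Taylor's formula, $\mathsf e_j$ is the sum of $e(x_j)+\delta\,De(x_j)y$, a
polynomial of degree at most $r+1$ and size $O(\delta^2)$, and a remainder of
size $O(\delta^k)$ in $C^{r+1}$. Thus, in $C^{r+1}[0,1]$,
\begin{align*}
U={}&-A\,D\phi\sum_{j<q}a_{j+1}e(x_j)
+A\delta\sum_{j<q}(a_j\phi-a_{j+1}yD\phi)\,De(x_j)\\
&+O\big(q(A^2+A\delta^2+\delta^k)\big).
\end{align*}

For the first sum, use
$e(x_j)=\tilde e(x_j)=\tilde\xi(x_{j+1})-\tilde\xi(x_j)$. Summation by parts
and unique ergodicity give
$$
c_\delta:=-\sum_{j<q}a_{j+1}e(x_j)
=\frac1q\sum_{j<q}\big(\xi(x_j)-\bar\xi\,\big)\tilde\xi(x_j)
\ \longrightarrow\ \int\xi^2-\Big(\int\xi\Big)^2>0 .
$$
For the second, note that $De$ has mean zero. Summation by parts and
Corollary \ref{c:dev} bound this term by $CA\delta^{1-\theta_2-\e}$. The
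remainder is $O(A(\delta^{k-3}+\delta^{1-2\e}))$. So there is $\sigma>0$,
independent of small $\e$, such that
$$
U=A\big(c_\delta D\phi+O(\delta^\sigma)\big)\quad\text{in }C^{r+1}[0,1].
$$

Insert this in \eqref{DU}. By \eqref{lower} and the H\"older continuity of
$\Psi$, if $2\e<\sigma$ then, for small $\delta$,
$$
|\cD(\tilde e-e)|\ge A\delta^{-r}
\big(c\,\delta^{\theta_*+\e}-C\delta^{\theta_*-\e+\sigma}\big)
\ge c'\delta^{\,k-(r+2-\theta_*)+3\e}.
$$
For small $\e$ the exponent is negative, which contradicts \eqref{bounded}.
\end{proof}

\appendix

\section{The hypotheses hold almost everywhere}\label{s:app}

Zorich's acceleration of Rauzy--Veech induction has an ergodic invariant
probability measure equivalent to Lebesgue measure, for which the logarithms
of the norms of the cocycle and its inverse are integrable \cite{Zo1}.
On $H$ the exponents are symmetric, nonzero, and simple at the top
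\cite{F2}. On the quotient by $H$ the cocycle is trivial, since it preserves
$\partial$. Apply Oseledets' theorem to the natural extension.
The quantity $\log(1/\ell_n)$ is asymptotic to the top exponent times the
number $t$ of accelerated steps. The norm of the $t$th accelerated matrix is
$e^{o(t)}$, and so is the number of elementary steps that it contains.
This gives (D2) and $\sum_n\ell_n^\e<\infty$.

On the natural extension, $G(0,j)$ is defined for all elementary times
$j\in\mathbb Z$. By the same estimates in both time directions,
$\sum_j\|G(0,j)\|$ is a measurable function, finite almost everywhere.
So is the number of steps needed to complete two successive positive blocks
\cite{MMY1}. Both are at most some integer $p$ on a set of positive measure.
By Birkhoff's theorem, almost every accelerated orbit visits this set with
positive frequency. Taking every $p$th visit gives (D3). By Fubini's theorem,
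(D2) and (D3) hold for almost every $T_0$, with a suitable choice of basis.

Positivity of the blocks gives $|I^{(n)}_\alpha|\ge\ell_{n_i'}$ for
$n\le n_i$, and
$q^{(n)}_\alpha\ge\max_\beta q^{(n_i)}_\beta\ge1/\ell_{n_i}$ for
$n\ge n_i'$. Since the visits have a limiting frequency,
$\log\ell_{n_{i+1}}/\log\ell_{n_i}\to1$. The bounds on lengths and return
times in (D1) follow. The last bound in (D1) is the convergent case of
Marchese's Khinchin theorem \cite{Mar}, and unique ergodicity is the theorem
of Masur and Veech \cite{Mas,V}.

\end{document}
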